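\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\tX}{\widetilde X}
\newcommand{\ess}{\beta_{\mathrm{ess}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Rm}{\operatorname{Rm}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Optimality of the pressure bound]
{Optimality of the pressure bound for resonances on negatively curved three-manifolds}
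\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the resonance free strip given by the topological pressure cannot be widened in general. There are convex cocompact three-manifolds, with curvature arbitrarily close to $-1$ and a trapped set of positive entropy, on which every wider strip contains a positive density of resonances. In particular, the analogue of the Jakobson--Naud conjecture fails in variable curvature. The proof uses a wave trace formula valid up to any multiple of the logarithm of the frequency, thermodynamic formalism, and a straightening of the phases of all closed geodesics up to that length.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Resonances}
Let $(X,g_0)$ be a convex cocompact hyperbolic three-manifold with non-elementary fundamental group $\Gamma$. Let $g$ be a smooth metric on $X$ that equals $g_0$ outside a compact set and has sectional curvatures in an interval $[-K_1^2,-K_2^2]$, with $K_1\ge K_2>0$. We call such a pair $(X,g)$ \emph{admissible}.

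Let $\Delta\ge0$ be the Laplacian of $g$. The resolvent $(\Delta-1-z^2)^{-1}$ continues meromorphically from $\Im z>1$ to the complex plane \cite{MM,GZ1}. Its poles are the \emph{resonances}. Put
\[
N(\beta,R)=\#\{\text{resonances } z:\ \Im z>\beta,\ |\Re z|\le R\},
\]
and let $\ess$ be the infimum of those $\beta$ for which $N(\beta,R)$ is bounded in $R$. The number $-\ess$ is the \emph{essential spectral gap}. This paper is about lower bounds for $\ess$.

\subsection{Thermodynamic formalism}
The unit vectors with bounded geodesics form the \emph{trapped set}, a compact hyperbolic set of the geodesic flow. Let $\cH$ be the rate at which the flow expands area on the unstable bundle. For a H\"older function $F$ on the trapped set, the \emph{pressure} is
\[
P(F)=\sup_\mu\Big(h_\mu+\int F\,d\mu\Big),
\]
where $\mu$ runs over the invariant probability measures and $h_\mu$ is the entropy. The letter $\gamma$ denotes an oriented closed geodesic, possibly an iterate, with length $L_\gamma$ and primitive length $L_\gamma^\sharp$. For every large enough constant $b$ one has \cite[Theorem 1.1]{PPS}
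\begin{equation}\label{pressure}
P(F)=\lim_{T\to\infty}\frac1T\log\sum_{T-b<L_\gamma\le T}\exp\int_\gamma F .
\end{equation}

The basic upper estimate for resonances is the \emph{pressure bound}
\begin{equation}\label{pbound}
\ess\le P(-\cH/2).
\end{equation}
It goes back to Patterson and Sullivan in constant curvature, and to Ikawa \cite{Ik} and Gaspard--Rice \cite{GR} for obstacles. Nonnenmacher and Zworski \cite{NZ} proved it for general hyperbolic trapped sets with $P(-\cH/2)<0$. They work with Euclidean ends or absorbing potentials, and the gluing method of \cite{DV} carries such estimates to hyperbolic ends.

The optimality of \eqref{pbound} is left open in \cite[\S1]{NZ}. The expectation stated there is that it is not optimal, apart from very special cases such as a single trapped orbit. A series of results supports this. Strictly wider strips exist for hyperbolic surfaces \cite{Naud,BD}, for hyperbolic manifolds of higher dimension \cite{St}, and for classes of convex obstacles \cite{PS}. See \cite{CD,So} for recent quantitative results on surfaces.

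Jakobson and Naud \cite{JN} conjectured that on hyperbolic surfaces the true value is
\begin{equation}\label{JNconj}
\ess=\tfrac12P(-\cH),
\end{equation}
that is, the gap is half the classical escape rate. The formula makes sense in any dimension and in variable curvature; see \cite{Moy} for a parallel conjecture on Anosov flows. Its right-hand side is strictly below the pressure line. Indeed, the equilibrium measure $\mu$ of $-\cH$ has positive entropy \cite{BR}, and
\begin{equation}\label{strict}
P(-\cH/2)\ge h_\mu-\tfrac12\int\cH\,d\mu=\tfrac12P(-\cH)+\tfrac12h_\mu .
\end{equation}

\subsection{Main result}
\begin{theorem}\label{main}
For every $\varepsilon>0$ there is an admissible $(X,g)$ with $\Gamma$ free of rank two, curvature in $[-1-\varepsilon,-1+\varepsilon]$ and $P(-\cH/2)<0$, which has the following property. For every $\eta>0$ there is $c>0$ such that
\begin{equation}\label{count}
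N\big(P(-\cH/2)-\eta,\,R\big)\ge cR\qquad\text{for all large }R.
\end{equation}
There is also such a manifold whose geodesic flow is topologically mixing on the trapped set, with $cR/\log R$ in place of $cR$.
\end{theorem}

Thus $\ess\ge P(-\cH/2)$ on these manifolds. The bound \eqref{pbound} cannot be improved by assuming positive entropy, mixing, or any amount of pinching. By \eqref{strict}, the formula \eqref{JNconj} is false in variable curvature. The proof does not use \eqref{pbound}.

The closest earlier lower bounds that we know are the following. Guillop\'e and Zworski \cite{GZ2} found sublinearly many resonances in sufficiently wide strips on hyperbolic surfaces. Schenck \cite{Sch} obtained a bound of this kind in variable curvature, under a separation hypothesis on the lengths. The lower bounds for $\ess$ in \cite{JN} lie below the value \eqref{JNconj}. The pressure bound is attained by a Walsh-quantized baker's map \cite{NZ2}, but we know of no published example of a Laplacian that attains it with positive entropy.

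\begin{remark}
Theorem \ref{main} makes no claim about constant curvature, surfaces, or Euclidean ends. In particular, it does not decide the conjecture of \cite{JN} in its original setting.
\end{remark}

\subsection{The wave trace at long times}
For $\psi\in C_c^\infty((0,\infty))$ and $\lambda>0$ put
\[
W(\psi,\lambda)=\text{0-tr}\int\psi(t)e^{i\lambda t}\cos\big(t\sqrt{\Delta-1}\big)\,dt .
\]
Here the 0-trace is the finite part of the integral of the kernel over the diagonal \cite{Bo}. For the operators below this integral has compact support. Let $\cP_\gamma$ be the linearized Poincar\'e map, and put
\[
a_\gamma=L_\gamma^\sharp\,|\det(I-\cP_\gamma)|^{-1/2}.
\]

\begin{theorem}\label{trace}
Let $(X,g)$ be admissible and let $B,N>0$. There are $m$ and $C$ such that, for all large $\lambda$ and all smooth $\psi$ supported in $[2,B\log\lambda]$,
\[
\Big|W(\psi,\lambda)-\frac12\sum_\gamma a_\gamma\psi(L_\gamma)e^{i\lambda L_\gamma}\Big|
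\le C\|\psi\|_{C^m}\Big(\lambda^{-1/2}\sum_{\dist(L_\gamma,\supp\psi)\le1}a_\gamma+\lambda^{-N}\Big).
\]
\end{theorem}

Our strategy is taken from Jakobson, Polterovich and Toth \cite{JPT}, who used it to bound the Weyl remainder on closed surfaces from below. They extend the trace formula of \cite{DG} to times $\epsilon\log\lambda$, evaluate the sum of the amplitudes by the pressure, and use the Dirichlet box principle to make the phases $\lambda L_\gamma$ nearly integer multiples of $2\pi$.

For resonances, the spectral side of the formula loses a fixed power of $\lambda$. To absorb this loss we need the trace formula, and the straightened phases, up to time $B\log\lambda$ with $B$ arbitrarily large. Theorem \ref{trace} provides the first of these. Its error is small compared with the sum of the amplitudes, which is all that is needed when the phases agree.

\subsection{Straightening the phases}
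The box principle is applied in \cite{JPT} to exponentially many unrelated lengths, and it reaches only times of order $\log\log\lambda$. It reaches much further if the lengths are combinations of finitely many numbers. We say that the length spectrum has \emph{rank at most $\nu$} if there are $\ell_1,\dots,\ell_\nu>0$ and $C_0$ such that, for every $\gamma$,
\begin{equation}\label{rank}
L_\gamma=\sum_{j=1}^\nu n_j\ell_j\qquad\text{with } n_j\in\Z,\quad \sum_j|n_j|\le C_0L_\gamma .
\end{equation}

\begin{theorem}\label{criterion}
Let $(X,g)$ be admissible, with length spectrum of rank at most $\nu$. For every $\eta>0$ there is $c>0$ such that, for all large $R$,
\[
N\big(P(-\cH/2)-\eta,\,R\big)\ge cR\,(\log R)^{1-\nu}.
\]
\end{theorem}

The classical counterpart of this mechanism is the slow mixing of suspension flows with locally constant roof function \cite{Ru,Po}. Manifolds satisfying \eqref{rank} are supplied by the next statement.

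\begin{prop}\label{graph}
For every $\varepsilon>0$ there is $\ell_0$ with the following property. Let $\cG$ be a finite connected trivalent metric graph with all edges longer than $\ell_0$. There is an admissible $(X,g)$, homotopy equivalent to $\cG$ and with curvature in $[-1-\varepsilon,-1+\varepsilon]$, on which each closed geodesic has the length of the shortest loop of $\cG$ in the same free homotopy class.
\end{prop}

In the construction, trapped geodesics branch in orthogonal directions in the past and in the future. This is a geometric version of the known failure of the fractal uncertainty principle for two orthogonal lines \cite{Dy}.

Section \ref{sec:aux} contains two lemmas. Theorem \ref{trace} is proved in Section \ref{sec:trace} and Theorem \ref{criterion} in Section \ref{sec:crit}. Section \ref{sec:graph} proves Proposition \ref{graph}, independently of the rest, and concludes the proof of Theorem \ref{main}.

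\section{Two auxiliary lemmas}\label{sec:aux}

\subsection{The resonance side of the trace}
We use two results of Borthwick \cite[Theorems 1.1 and 1.2]{Bo}, written in the variable $z$, where his spectral parameter is $1-iz$. Let $\mathcal R$ be the set of resonances, with multiplicity, enlarged by the points $-ik$, $k\ge1$, with the multiplicities specified in \cite{Bo}. Then
\begin{equation}\label{global}
\#\{z\in\mathcal R:|z|\le R\}=O(R^3).
\end{equation}
Moreover, with $\hat\psi(w)=\int\psi(t)e^{-iwt}dt$ and $\chi(X)$ the Euler characteristic,
\begin{equation}\label{poisson}
W(\psi,\lambda)=\frac12\sum_{z\in\mathcal R}\hat\psi(z-\lambda)
-\chi(X)\int\psi(t)e^{i\lambda t}\frac{\cosh(t/2)}{(2\sinh(t/2))^3}\,dt .
\end{equation}

Fix $b$ for which \eqref{pressure} holds with $F=-\cH/2$. Fix $\varphi\in C_c^\infty((-b-2,2))$ with $\varphi\ge0$ and $\varphi=1$ on $[-b-1,1]$. Let $B\ge4$ and $0<\sigma<1/4$, and let $\mu_\sigma$ be the uniform probability measure on $[-\sigma,\sigma]$. For a large integer $n$ put
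\[
T=Bn,\qquad \psi_n=\varphi(\cdot-T)*\mu_\sigma^{*2n}.
\]
Then $\psi_n\ge0$, the norms $\|\psi_n\|_{C^m}$ are bounded in $n$, and
\begin{equation}\label{psin}
\supp\psi_n\subset[T-3\sigma n,T+3\sigma n],\qquad \psi_n\ge1/n\ \text{ on }[T-b,T].
\end{equation}
To see the last inequality, note that $\mu_\sigma^{*2n}$ is the law of the difference of two independent variables with law $\mu_\sigma^{*n}$. Their range is covered by $n$ unit intervals, so they fall in the same interval with probability at least $1/n$.

\begin{lemma}\label{upper}
Let $\beta\in\R$, $M\ge1/\sigma$ and $M<\lambda\le e^{n+1}$. Suppose that no resonance satisfies both $\Im z>\beta$ and $|\Re z-\lambda|\le M$. Then, for every $N$ and all large $n$,
\[
|W(\psi_n,\lambda)|\le Ce^{3n}\Big(e^{\beta T+3\sigma|\beta|n}+e^{2T}(\sigma M)^{-2n}\Big)+C_N\lambda^{-N},
\]
with constants independent of $n$ and $\lambda$.
\end{lemma}

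\begin{proof}
We have $\hat\psi_n(w)=e^{-iwT}\hat\varphi(w)\big(\sin(\sigma w)/(\sigma w)\big)^{2n}$. Hence
\[
|\hat\psi_n(w)|\le C(1+|w|)^{-4}\,e^{T\Im w+3\sigma n|\Im w|}\min\big(1,|\sigma w|^{-2n}\big).
\]
The exponential increases with $\Im w$, because $T>3\sigma n$. Every $z\in\mathcal R$ has either $\Im z\le\beta$, or $\Im z\le1$ and $|z-\lambda|>M$. These two cases give the two terms in the bracket. By \eqref{global},
\[
\sum_{z\in\mathcal R}(1+|z-\lambda|)^{-4}\le Ce^{3n}.
\]
The integral in \eqref{poisson} is $O(\lambda^{-N})$ by integration by parts.
\end{proof}

\subsection{Polynomial bounds on the universal cover}
Let $\tX$ be the universal cover of $(X,g)$. Its curvature tensor is bounded together with all its derivatives. For $x,y\in\tX$ let $r=r(x,y)$ be the distance, and let $y_s$, $0\le s\le1$, be the geodesic from $x$ to $y$ with constant speed $r$. Let $\Theta(x,y)\ge1$ be the volume density at $y$ in normal coordinates centered at $x$.

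Call a smooth function on $\tX\times\tX$ \emph{tame} if it and each of its covariant derivatives are bounded by some polynomial in $r$.

\begin{lemma}\label{tame}
The functions $r^2$ and $\log\Theta$ are tame. If $F$ is tame, then so is $F(x,y_s)$, uniformly in $s$.
\end{lemma}

\begin{proof}
Let $x(\epsilon)$ and $y(\epsilon)$ be geodesics of speed at most one. It suffices to bound all $\epsilon$-derivatives along such pairs. These determine the symmetrized covariant derivatives, and the others differ from them by curvature terms of lower order.

Let $c(\epsilon,s)$ be the geodesic from $x(\epsilon)$ to $y(\epsilon)$. Put $\dot c=\partial_sc$ and $V_k=\nabla_\epsilon^{k-1}\partial_\epsilon c$. Differentiating $\nabla_s\dot c=0$ and commuting derivatives gives, by induction on $k$,
\[
\nabla_s^2V_k+\Rm(V_k,\dot c)\dot c=F_k .
\]
Here $F_1=0$, and $F_k$ is a universal polynomial in the curvature tensor and its derivatives, in $\dot c$, and in $V_j,\nabla_sV_j$ with $j<k$. At $s=0$ and $s=1$ we have $|V_1|\le1$, and $V_k=0$ for $k\ge2$.

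Since the curvature is negative, $|V_k|''\ge-|F_k|$ wherever $V_k\ne0$. The maximum principle gives $\sup_s|V_k|\le1+\sup_s|F_k|$. The equation now bounds $\nabla_s^2V_k$, and interpolation bounds $\nabla_sV_k$. By induction, all $V_k$ and $\nabla_sV_k$ are bounded by polynomials in $r$. The same is then true of all $\nabla_\epsilon^k\dot c$. This proves the claims about $r^2=|\dot c|^2$ and $F(x,y_s)$.

The function $h=r\partial_r\log\Theta=-\Delta_y(r^2/2)-3$ is tame and vanishes on the diagonal. Therefore
\[
\log\Theta(x,y)=\int_0^1h(x,y_s)\,\frac{ds}s
=\int_0^1\!\!\int_0^1\big(\partial_\tau h(x,y_\tau)\big)\big|_{\tau=ss'}\,ds'\,ds .
\]
The last integrand is $d_yh(\dot c)$ evaluated at $(x,y_\tau)$, which is tame uniformly in $\tau$.
\end{proof}

\begin{remark}
The estimates of \cite{Be} used in \cite{JPT} allow an exponential loss for each derivative, which restricts the time to $\epsilon\log\lambda$. That WKB expansions along unstable manifolds persist for any logarithmic time is known from \cite{AN,NZ}. Lemma \ref{tame} expresses the same phenomenon for the Hadamard parametrix.
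\end{remark}

\section{Wave trace asymptotics beyond the Ehrenfest time}\label{sec:trace}

\subsection{Plan of the argument}
We prove Theorem \ref{trace} by the method of \cite{CdV,Don}: construct a parametrix on $\tX$, sum over $\Gamma$, and apply stationary phase near each axis. The point is to keep the estimates uniform.

In this section $T=B\log\lambda$, so every power of $T$ is $\lambda^{o(1)}$. We normalize $\|\psi\|_{C^m}\le1$. A term is \emph{negligible} if it can be made $O(\lambda^{-N})$, for any prescribed $N$, by taking $m$ and the order of the parametrix large. Multiplication by $e^{CT}=\lambda^{CB}$ preserves this property if $C$ depends only on $(X,g)$.

\subsection{Hadamard parametrix}
Put $Q=\Delta-1$, and let $E(t,x,y)$, $t>0$, be the kernel of $\sin(t\sqrt Q)/\sqrt Q$ on $\tX$. For $t>0$ define
\[
E_0=\frac{\delta(t-r)}{4\pi r},\qquad
E_k=\frac{(t^2-r^2)_+^{k-1}}{2\pi\,4^k(k-1)!}\quad(k\ge1).
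\]
Let $u_k=\Theta^{-1/2}v_k$, where $v_0=1$ and
\[
v_k(x,y)=-\int_0^1s^{k-1}\big(\Theta^{1/2}Q_y\Theta^{-1/2}v_{k-1}\big)(x,y_s)\,ds .
\]
By Lemma \ref{tame} and induction, every $v_k$ is tame. Hadamard's construction \cite[\S17.4]{Ho} shows that $S=E-\sum_{k\le p}u_kE_k$ vanishes for $r>t$ and solves
\[
(\partial_t^2+Q_y)S=-(Q_yu_p)E_p
\]
with zero initial data.

Let $j\le p-4$. The $j$-th time derivative of the right-hand side is $C^2$ in $y$, with bounds polynomial in $t$. It is supported in a ball of volume $O(e^{2K_1t})$. Since $Q\ge-1$, the operator $\sin(t\sqrt Q)/\sqrt Q$ has norm at most $te^t$ on the domain of $\Delta$. In dimension three this domain embeds in $L^\infty$. Duhamel's formula therefore gives
\[
|\partial_t^jS|\le C_p\,e^{(K_1+2)t},\qquad j\le p-4 .
\]
The exponent does not depend on $p$.

Let $\tilde k(x,y)=\int\psi(t)e^{i\lambda t}\partial_tE(t,x,y)\,dt$. Integration by parts in $t$ shows that $S$ contributes a negligible term. With $J=r^2\Theta$, the term $u_0E_0$ contributes
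\[
-\frac{e^{i\lambda r}}{4\pi\sqrt J}\big(i\lambda\psi(r)+\psi'(r)\big).
\]
For $k\ge1$ we integrate by parts repeatedly on $[r,\infty)$. Up to a negligible term, $u_kE_k$ contributes $u_ke^{i\lambda r}$ times a finite sum of terms $\lambda^{-j}r^l\psi^{(l')}(r)$, $j\ge0$, with constant coefficients. Altogether,
\begin{equation}\label{kernel}
\tilde k(x,y)=-\frac{i\lambda\,e^{i\lambda r}}{4\pi\sqrt J}\Big(\psi(r)+\lambda^{-1}\omega(x,y)\Big)+\text{negligible}.
\end{equation}
The function $\omega$ vanishes unless $r\in\supp\psi$. Its derivatives up to any prescribed order are $O(T^C)$ when $m$ is large. All terms in \eqref{kernel} vanish for $r>T$.

\subsection{Summation over the group}
On $X$, the diagonal of the kernel is $\sum_{\gamma\in\Gamma}\tilde k(x,\gamma x)$. Let $Y$ be the set of points of $X$ that lie within distance $T$ of $\supp(g-g_0)$ or on a noncontractible loop of length at most $T$.

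Outside $Y$ only the identity can contribute. By finite propagation speed, its contribution is the same as on $\Hy^3$. It is zero, because there $E=\delta(t-r)/(4\pi\sinh r)$. Hence $W(\psi,\lambda)$ is an ordinary integral over $Y$.

The set $Y$ lies within distance $O(T)$ of the convex core of $g_0$, so its volume is $O(e^{CT})$. The injectivity radius is bounded below, so each $x$ has $O(e^{CT})$ translates within distance $T$. Thus
\begin{equation}\label{volume}
\int_Y\#\{\gamma\in\Gamma:r(x,\gamma x)\le T\}\,dx=O(e^{CT}),
\end{equation}
where $C$ depends only on $(X,g)$. Pointwise negligible terms therefore remain negligible after summation and integration.

The first term of \eqref{kernel} vanishes on the diagonal of $\tX$, so the identity contributes a negligible amount. We group the other elements into conjugacy classes, which correspond to the closed geodesics. Up to a negligible error,
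\begin{equation}\label{unfold}
W(\psi,\lambda)=-\frac{i\lambda}{4\pi}\sum_\gamma\int_{Z_\gamma\backslash\tX}
e^{i\lambda d(x)}\,\frac{\psi(d(x))+\lambda^{-1}\omega(x,\gamma x)}{\sqrt{J(x,\gamma x)}}\,dx .
\end{equation}
Here $Z_\gamma$ is the cyclic centralizer of $\gamma$, and $d(x)=r(x,\gamma x)$.

\subsection{Stationary phase}
The function $d$ is convex and takes its minimum $L_\gamma$ on the axis of $\gamma$. It is bounded below by the systole. By Lemma \ref{tame}, the derivatives of $d$ and of $\log J(x,\gamma x)$ are $O(T^C)$ where $d\le T+1$.

Let $\mathsf H$ be the Hessian of $d$ at a point of the axis, restricted to the normal plane. By the second variation formula, $\mathsf H(w,w)$ is the minimum of the index form over normal fields $V$ on $[0,L_\gamma]$ with end values $w$ and $d\gamma(w)$. The index form is at least $\int(|V'|^2+K_2^2|V|^2)$. For an upper bound we use a test field supported near the two ends. This gives, uniformly in $\gamma$,
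\begin{equation}\label{hess}
C^{-1}\le\mathsf H\le C .
\end{equation}

Let $J_0$ be the value of $J(x,\gamma x)$ at this point of the axis. Write $\cP_\gamma$ in $2\times2$ blocks $P_{ij}$, acting on the value and the derivative of a normal Jacobi field. Then
\[
J_0=|\det P_{12}|,\qquad
\mathsf H=P_{12}^{-1}P_{11}+P_{22}P_{12}^{-1}-P_{12}^{-1}-(P_{12}^{-1})^{t}.
\]
Since $\cP_\gamma$ is symplectic, $P_{21}=P_{22}P_{12}^{-1}P_{11}-(P_{12}^{-1})^t$. Taking the Schur complement of $-P_{12}$ in $I-\cP_\gamma$ gives the standard identity
\begin{equation}\label{hill}
J_0\det\mathsf H=|\det(I-\cP_\gamma)| .
\end{equation}

Put $\rho=\lambda^{-1/10}$. We split each integral in \eqref{unfold} by a smooth cutoff that equals $1$ within distance $\rho$ of the axis and $0$ beyond distance $2\rho$.

Along a geodesic normal to the axis, the derivative of $d$ at distance $\rho$ is at least $c\rho$, by \eqref{hess} and Taylor's formula. By convexity, $|\nabla d|\ge c\rho$ at all greater distances. On the outer part we integrate by parts with $(i\lambda)^{-1}|\nabla d|^{-2}\nabla d$. Each step gains $\lambda^{-1}\rho^{-2}T^C\le\lambda^{-1/2}$. By \eqref{volume}, the sum of the outer parts is negligible.

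On the inner part $d=L_\gamma+O(\rho^2)$, so only geodesics with $\dist(L_\gamma,\supp\psi)\le1$ contribute. Use Fermi coordinates $(s,w)$, $0\le s<L_\gamma^\sharp$, and substitute $w=\rho w'$. Since $\rho T^C\to0$, the following hold on $|w'|\le2$, uniformly in $\gamma$ and $s$:
\begin{itemize}
\item the phase $\rho^{-2}(d-L_\gamma)$ is bounded in each $C^k$, and its Hessian is $\mathsf H+o(1)$;
\item the ratio $(J_0/J)^{1/2}$ and the volume density are bounded in each $C^k$ and equal $1$ at $w'=0$.
\end{itemize}
Stationary phase \cite[Theorem 7.7.5]{Ho}, with large parameter $\lambda\rho^2=\lambda^{4/5}$, evaluates the integral in $w$ as
\[
\frac{2\pi i}{\lambda}\,\frac{e^{i\lambda L_\gamma}}{\sqrt{J_0\det\mathsf H}}\Big(\psi(L_\gamma)+O(\lambda^{-1/2})\Big).
\]
The term containing $\omega$ is absorbed in the error. Multiplying by $-i\lambda/(4\pi)$, using \eqref{hill} and integrating in $s$, we get
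\[
\tfrac12a_\gamma e^{i\lambda L_\gamma}\big(\psi(L_\gamma)+O(\lambda^{-1/2})\big).
\]
Summation over $\gamma$ proves Theorem \ref{trace}. \qed

\section{Proof of Theorem \ref{criterion}}\label{sec:crit}

\subsection{The sum of the amplitudes}
Write $P=P(-\cH/2)$. The two expanding eigenvalues of $\cP_\gamma$ have modulus at least $e^{K_2L_\gamma}$, and the product of their moduli is $\exp\int_\gamma\cH$. The other two eigenvalues are their inverses. Hence $a_\gamma$ is comparable to $L_\gamma^\sharp\exp(-\frac12\int_\gamma\cH)$, and \eqref{pressure} gives
\begin{equation}\label{amps}
\sum_{t-b<L_\gamma\le t}a_\gamma=e^{Pt+o(t)},\qquad t\to\infty .
\end{equation}

We may assume $0<\eta<1$. Put $\beta=P-\eta$, and fix the constants of Lemma \ref{upper} by
\[
B=\frac4\eta,\qquad \sigma=\frac1{24(|P|+1)},\qquad 2\log(\sigma M)=4+(2+|P|)B .
\]
For large $R$ let $n=\lfloor\log R\rfloor$ and $T=Bn$. Call $\lambda\in[\sqrt R,R]$ \emph{good} if
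\[
\cos(\lambda L_\gamma)\ge\tfrac12\qquad\text{whenever }L_\gamma\le2T .
\]

\subsection{A resonance near each good frequency}
Let $\lambda$ be good. The function $\psi_n$ is supported in $[2,2T]$, and $2T\le4B\log\lambda$. Theorem \ref{trace}, applied with $4B$, and \eqref{psin} give
\[
\Re W(\psi_n,\lambda)\ge\frac1{4n}\sum_{T-b<L_\gamma\le T}a_\gamma
-Ce^{-n/4}\sum_{|L_\gamma-T|\le3\sigma n+1}a_\gamma-C_Ne^{-Nn/2}.
\]
By \eqref{amps}, the first sum is $e^{PT+o(n)}$. The second is at most $e^{PT+n/8+o(n)}$, because $3\sigma|P|\le1/8$. Taking $N$ large, we obtain
\begin{equation}\label{lower}
|W(\psi_n,\lambda)|\ge e^{PT-o(n)},
\end{equation}
uniformly over good $\lambda$.

Suppose that no resonance has $\Im z>\beta$ and $|\Re z-\lambda|\le M$. Since $\eta T=4n$ and $3\sigma|\beta|\le1/8$, Lemma \ref{upper} with $N$ large gives
\[
|W(\psi_n,\lambda)|\le C\big(e^{PT-7n/8}+e^{PT-n}\big).
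\]
For large $R$ this contradicts \eqref{lower}. So for each good $\lambda$ there is a resonance with
\begin{equation}\label{near}
\Im z>P-\eta,\qquad|\Re z-\lambda|\le M .
\end{equation}

\subsection{Counting good frequencies by the box principle}
We look for good frequencies of the form $\lambda=2\pi q/\ell_1$ with $q\in\Z$. Let $q_0=\lfloor R\ell_1/2\pi\rfloor$ and $k=\lceil12C_0T\rceil$. Divide $(\R/\Z)^{\nu-1}$ into $k^{\nu-1}$ cubes of side $1/k$. One cube contains at least $q_0k^{1-\nu}$ of the points
\[
(q\ell_2/\ell_1,\dots,q\ell_\nu/\ell_1),\qquad 0\le q\le q_0 .
\]
Subtracting the smallest such $q$ from each of them, we obtain at least $q_0k^{1-\nu}$ integers $q\in[0,q_0]$ with $\dist(q\ell_j/\ell_1,\Z)\le1/k$ for all $j$. For $\nu=1$ every $q$ has this property.

For these $q$ and for $L_\gamma\le2T$, the relation \eqref{rank} gives
\[
\dist(\lambda L_\gamma/2\pi,\Z)\le2C_0T/k\le1/6 .
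\]
Discarding the $O(\sqrt R)$ values with $\lambda<\sqrt R$ leaves at least $cR(\log R)^{1-\nu}$ good frequencies. They are $2\pi/\ell_1$-separated, so one resonance satisfies \eqref{near} for only boundedly many of them. Hence
\[
N(P-\eta,R+M)\ge c'R(\log R)^{1-\nu},
\]
which proves the theorem. \qed

\section{Metrics with the length spectrum of a graph}\label{sec:graph}

We make every trapped geodesic orthogonal to a finite system of wave fronts, with constant travel time from one front to the next. Along the edges of the graph, suitable fronts exist in the hyperbolic metric. At the vertices they must be turned by a right angle, and a small conformal change of the metric achieves this.

\subsection{The hyperbolic manifold}
On the upper half-space $\{(y_1,y_2,y_3):y_3>0\}$ introduce the global coordinates
\[
u=\log\frac{y_1^2+y_3^2}{y_3},\qquad x=\frac{y_1}{y_1^2+y_3^2},\qquad y=y_2 .
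\]
The point $(x,e^{-u})$ is the image of $(y_1,y_3)$ under an inversion, so the hyperbolic metric is
\begin{equation}\label{model}
g_0=du^2+e^{2u}dx^2+(e^{-u}+e^ux^2)^2dy^2 .
\end{equation}
Thus $|du|=1$, and the lines on which $x$ and $y$ are constant are geodesics. Along them, in the orthonormal frame directed by $(\partial_x,\partial_y)$, the Hessian of $u$ is
\begin{equation}\label{hessu}
\diag\Big(1,\,-\frac{1-e^{2u}x^2}{1+e^{2u}x^2}\Big).
\end{equation}
The map $\tau_\ell(u,x,y)=(u+\ell,e^{-\ell}x,e^\ell y)$ is an isometry.

The totally geodesic planes $\{x=0\}$ and $\{y=0\}$ have upper half-plane coordinates $(y,e^u)$ and $(x,e^{-u})$. Let $\cT_+\subset\{x=0\}$ be the ideal triangle with two sides $y=\pm\frac12$ meeting at the cusp $u=+\infty$. Let $\cT_-\subset\{y=0\}$ be the ideal triangle with two sides $x=\pm\frac12$ meeting at the cusp $u=-\infty$.

Orient the edges of $\cG$. For each vertex take a copy of $\Hy^3$ containing an ideal triangle, and label its three cusps by the half-edges at that vertex. Let $e$ be an edge of length $\ell$. Identify the copy at the origin of $e$ with the model, preserving orientation, so that the triangle becomes $\cT_+$ and the labelled cusp is $u=+\infty$. Identify the copy at the end of $e$ with the model so that the triangle becomes $\tau_\ell\cT_-$ and the labelled cusp is $u=-\infty$.

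Cut both copies along the plane orthogonal to the axis $\{x=y=0\}$ at $u=\ell/2$. Keep the parts containing the centers of the triangles, and glue them along this plane. Do this for every edge.

If $\ell_0$ is large, the three half-spaces removed from each copy have disjoint closures in the closed ball. The result is then a Schottky manifold $(X,g_0)$. It is convex cocompact, and it retracts onto a copy of $\cG$ formed by the axis segments between the centers.

Fix a large $D$, depending only on $\varepsilon$. We take $\ell_0$ much larger than $D$. In each cusp we place a \emph{gate} with coordinates $(p,q)$:
\[
\{u=D\},\ (p,q)=(y,x)\ \text{ for }\cT_+;\qquad
\{u=-D\},\ (p,q)=(x,y)\ \text{ for }\cT_- .
\]
The gate of $\tau_\ell\cT_-$ is obtained by applying $\tau_\ell$. Two sides of the triangle cross the gate orthogonally, at $(p,q)=(\pm\frac12,0)$. At these points $\partial_p$ is tangent to the plane of the triangle and $\partial_q$ is normal to it.

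The three gates of a triangle meet its plane in horocycles lying at distance $D$ beyond the three mutually tangent ones. So the segment of each side between two gates has length $2D$.

A line with constant $x$ and $y$ that leaves one gate of an edge at $(p',q')$ reaches the other gate after time $\ell-2D$, at the point
\begin{equation}\label{edge}
(p,q)=(e^\ell q',\,e^{-\ell}p').
\end{equation}
This holds in both directions. If $|p|,|p'|\le1$, the line stays in the \emph{corridor}
\[
\{D\le u\le\ell-D,\ |x|\le e^{-\ell},\ |y|\le1\}.
\]
The corridor is within distance $1$ of the axis, so it lies in the parts that were kept.

\subsection{Turning the wave fronts}
Let $c:[-D,D]\to X$ be a side segment between two gates, parametrized by arclength. Take the parallel normal frame $(e_1,e_2)$ with $e_1$ in the plane of the triangle, and let $(t,w)$ be the corresponding Fermi coordinates.

Near the end $t=\pm D$, let $U_\pm$ be the function $u$ of that cusp, with its sign and an additive constant chosen so that $U_\pm(c(t))=t$. Then $|dU_\pm|=1$, the gate is $\{U_\pm=\pm D\}$, and
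\[
U_\pm=t+\tfrac12\langle A_\pm(t)w,w\rangle+O(|w|^3).
\]
By \eqref{hessu}, for either type of cusp and for $D-2\le\pm t\le D$,
\[
A_-=\diag(1,-1)+O(e^{-2D}),\qquad A_+=\diag(-1,1)+O(e^{-2D}),
\]
with the errors measured in $C^1$.

Choose a smooth function $\theta(t)$ equal to $0$ for $t\le-D+2$ and to $\pi/2$ for $t\ge D-2$, with $|\theta'|\le C/D$. Let $O_\theta$ be the rotation by $\theta$, and put
\[
A_0=O_\theta\diag(1,-1)O_\theta^{-1}.
\]
Use a partition of unity in $t$ to define a function $U$ near $c$ that equals $U_\pm$ for $\pm t\ge D-1$ and equals $t+\frac12\langle A_0w,w\rangle$ for $|t|\le D-2$. Then
\[
U=t+\tfrac12\langle Aw,w\rangle+O(|w|^3),\qquad A=A_0+O(e^{-2D})\text{ in }C^1 .
\]
Since $A_0^2=I$, we have $A'+A^2-I=O(1/D)$. The coefficient of $dt^2$ in $g_0$ is $\cosh^2|w|$, so
\[
|dU|_{g_0}^2=1+\langle(A'+A^2-I)w,w\rangle+O(|w|^3).
\]

Let $\chi$ be a fixed cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $\rho>0$ put
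\[
f=\chi(|w|/\rho)\log|dU|_{g_0}.
\]
This function vanishes for $|t|\ge D-1$, so it extends smoothly by zero. The expansion above gives
\[
\|f\|_{C^2}\le C/D+C_D\,\rho ,
\]
where $C$ is an absolute constant.

Carry out this construction for every side. For small $\rho$ the supports are disjoint, because the side segments are. The supports also miss the corridors: the parts $|t|\le D-1$ of the three sides of $\cT_+$ lie in $\{u\le D-1\}$, and similarly for $\cT_-$.

Let $g=e^{2f}g_0$, where $f$ now denotes the sum over all sides. Taking first $D$ large and then $\rho$ small, we make the curvature of $g$ negative and within $\varepsilon$ of $-1$. There are only finitely many types of vertex, so none of these choices depends on $\cG$.

For $|w|<\rho$ we have $|dU|_g=1$. Hence the gradient lines of $U$ near $c$ are unit speed geodesics of $g$. They pass from one gate to the other in time exactly $2D$. At both ends they continue as lines with constant $x$ and $y$.

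\subsection{Transit across a vertex}
The gradient lines of $U$ define a map $(p,q)\mapsto(p',q')$ between the two gates, near the endpoints of $c$. We claim that
\begin{equation}\label{twist}
\partial q'/\partial p\ne0\quad\text{at }c(-D).
\end{equation}
The linearized gradient flow is $\dot w=Aw$. In the rotating frame $v=O_\theta^{-1}w$ it becomes
\[
\dot v=\big(\diag(1,-1)+O(1/D)\big)v .
\]
For large $D$ the cone $|v_2|\le|v_1|$ is forward invariant. The vector $\partial_p$ is parallel to $e_1$, so it starts in this cone. Therefore $v_1(D)\ne0$. Since $\theta(D)=\pi/2$, this is the $e_2$-component of $w(D)$ up to sign, which proves \eqref{twist}.

By the implicit function theorem there are $\delta>0$ and continuous functions $F,F':[-\delta,\delta]^2\to[-1,1]$ with the following property. The gradient line entering at $(F(q,q'),q)$ stays in $|w|<\rho$ and leaves at $(F'(q,q'),q')$. The same holds for the side traversed backwards. The number $\delta$ does not depend on $\cG$, and we require $e^{-\ell_0}\le\delta$.

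\subsection{The closed geodesics}
Every nontrivial free homotopy class in $\cG$ is represented by a closed edge path without backtracking, and this path is the shortest loop in its class. Let its edges have lengths $l_j$, $j\in\Z/k\Z$. At the vertex preceding the $j$-th edge, the path uses two distinct half-edges. They determine an oriented side, with functions $F_j,F_j'$.

By \eqref{edge}, gradient lines near these sides join, through the corridors, into a closed curve if
\[
q_j'=e^{-l_j}F_{j+1}(q_{j+1},q_{j+1}'),\qquad
q_{j+1}=e^{-l_j}F_j'(q_j,q_j')\qquad\text{for all }j .
\]
The right-hand sides define a continuous map of $[-\delta,\delta]^{2k}$ to itself. Brouwer's theorem provides a solution.

The resulting curve is a closed geodesic of $g$, freely homotopic to the given path. Its length is
\[
\sum_j\big(2D+(l_j-2D)\big)=\sum_jl_j .
\]
In negative curvature a free homotopy class contains at most one closed geodesic, and the trivial class contains none. So we have found all closed geodesics, and Proposition \ref{graph} is proved. \qed

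\subsection{Proof of Theorem \ref{main}}
We may assume $\varepsilon<1/2$. Let $\cG$ consist of two vertices joined by three edges, so that $\Gamma$ is free of rank two. Apply Proposition \ref{graph} with all edge lengths at least $\ell$, where $\ell>\ell_0$ is large.

There are $O(2^k)$ paths with $k$ edges and no backtracking. By \eqref{pressure}, the topological entropy is therefore at most $(\log2)/\ell$. Since $\cH\ge2\sqrt{1-\varepsilon}$, we get
\[
P(-\cH/2)\le\frac{\log2}{\ell}-\sqrt{1-\varepsilon}<0 .
\]

If the three edges have length $\ell$, then \eqref{rank} holds with $\nu=1$, and Theorem \ref{criterion} gives \eqref{count}.

If the edge lengths are $\ell,\ell,\sqrt2\,\ell$, then \eqref{rank} holds with $\nu=2$, and Theorem \ref{criterion} gives the lower bound $cR/\log R$. In this case there are closed geodesics of the incommensurable lengths $2\ell$ and $(1+\sqrt2)\ell$. The lengths thus generate a dense subgroup of $\R$, so the flow is topologically mixing on the trapped set \cite{Da}. \qed

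\end{document}
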